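\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{lem}{Lemma}
\newtheorem{thm}{Theorem}

\newcommand{\pr}{\noindent{\bf Proof}. }
\newcommand{\re}{\noindent{\bf Remark}. }
\newcommand{\eop}{\hfill$\square$\bigskip}
\newcommand{\hs}{\hspace{1cm}}
\newcommand{\pa}{\partial}
\newcommand{\al}{\alpha}
\newcommand{\De}{\Delta}
\newcommand{\de}{\delta}
\newcommand{\Ga}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\ep}{\epsilon}
\newcommand{\si}{\sigma}
\newcommand{\om}{\omega}
\newcommand{\oo}{\omega^{\circ}}
\newcommand{\cB}{{\cal B}}
\newcommand{\cD}{{\cal D}}
\newcommand{\cE}{{\cal E}}
\newcommand{\cH}{{\cal H}}
\newcommand{\cJ}{{\cal J}}
\newcommand{\cL}{{\cal L}}
\newcommand{\cO}{{\cal O}}
\newcommand{\cX}{{\cal X}}
\newcommand{\cZ}{{\cal Z}}
\newcommand{\bbE}{{\mathbb{E}}}
\newcommand{\bbR}{{\mathbb{R}}}
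\newcommand{\bbZ}{{\mathbb{Z}}}
\newcommand{\im}{\mathrm{Im}\,}

\begin{document}

\title{Infinite volume limit and conformal invariance for the critical long range $\phi^4$ model in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For small $\ep>0$ the weakly coupled $\phi^4$ model on $\bbZ^3$ with kinetic term $(-\De)^{(3+\ep)/4}$ is shown to have a critical scaling limit which is non-Gaussian, reflection positive, and invariant under all M\"obius transformations of $\bbR^3$. The proof is a self-contained renormalization group analysis in infinite volume.
\end{abstract}

\section{Introduction}

\subsection{overview}

Our model is a system of real spins $\phi_x$ on $\bbZ^3$ with formal Hamiltonian
\begin{equation} \label{ham}
\frac12 \big(\phi, (-\De)^{\al/2} \phi\big) + \sum_x \big( \la \phi_x^4 + \mu \phi_x^2 \big)
\end{equation}
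Here $\De$ is the lattice Laplacian, $\la>0$, and with $\ep$ small and positive we put
\begin{equation}
\al = \frac{3+\ep}{2} \hs \ka = \frac{3-\al}{2} = \frac{3-\ep}{4}
\end{equation}
Distinct spins are coupled by
\begin{equation} \label{coupling}
\cJ(x-y) = -(-\De)^{\al/2}(x,y) = \frac{\sin(\pi\al/2)}{\pi} \int_0^\infty t^{\al/2} (t-\De)^{-1}(x,y)\, dt
\end{equation}
This is positive and comparable to $|x-y|^{-3-\al}$ \cite{Sla18}, so the model is a long range ferromagnet. For $\la=\mu=0$ it is Gaussian with covariance $G=(-\De)^{-\al/2}$. The continuum version of $G$ is the operator $C$ with symbol $|p|^{-\al}$, whose kernel is a multiple of $|x-y|^{-2\ka}$.

The quartic term is marginal at $\ep=0$. For $\ep>0$ the critical point should be governed by a non-Gaussian fixed point of the renormalization group (RG) \cite{FMN72}, and its scaling limit should be an interacting conformal field theory on $\bbR^3$. Our aim is to construct this limit and prove its conformal invariance.

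The starting point is the work of Dimock \cite{Dim09} on the dipole gas, where an RG flow to a Gaussian fixed point is turned into a true infinite volume limit. He points out that the RG results on non-Gaussian fixed points, due to Brydges, Dimock, and Hurd \cite{BDH98}, Brydges, Mitter, and Scoppola \cite{BMS03}, and Abdesselam \cite{Abd07}, hold in finite volume or in a formal infinite volume, and he proposes taking the actual limit for these too. The fixed point of \cite{BMS03} is the one associated with (\ref{ham}).

Since then Slade \cite{Sla18} has computed the exponents of the susceptibility and the specific heat of (\ref{ham}) to first order in $\ep$. Lohmann, Slade, and Wallace \cite{LSW17} have shown that the critical two point function is $(1+\cO(\ep))G$ at long distance. Both papers take $\la$ in a narrow window of order $\ep$. Scale invariant limits have been constructed for a hierarchical version by Abdesselam, Chandra, and Guadagni \cite{ACG13}, and for a fermionic analogue by Giuliani, Mastropietro, Rychkov, and Scola \cite{GMR21}, \cite{GMRS24}. Paulos, Rychkov, van Rees, and Zan \cite{PRRZ16} have argued for conformal invariance to all orders in $\ep$. Existence, reflection positivity, and conformal invariance of the limit, and its identification with a lattice scaling limit, are stated as conjectures by Abdesselam \cite{Abd18}. The model for such a result is the planar Ising magnetization field \cite{CGN15}, \cite{CHI15}, but the methods used there are confined to two dimensions.

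Several ingredients of our proof are borrowed. The polymer representation and the use of counterterms which sum to zero come from the Brydges--Slade method \cite{Bry09}, \cite{Dim09}. As in \cite{Dim09} we run the flow for translation invariant data on the whole space and compare it with a finite volume by locality. The choice of $\la^{-1/4}$ as the unit of field and the use of Sobolev regulators follow \cite{BDH98}, \cite{BMS03}, and complex fields were used in this context by Gaw\c edzki and Kupiainen \cite{GaKu85}. Observables are treated as position dependent data as in \cite{ACG13}, with the help of a cluster expansion as in \cite{LSW17}. The idea that scale invariance implies conformal invariance when there is no vector operator of dimension $d-1$ is from the physics literature \cite{Pol88}, \cite{DTW16}.

\subsection{the main result}

Gibbs measures for (\ref{ham}) are tempered solutions of the DLR equations, as in \cite{GPPS}. For real $f\in C_c^\infty(\bbR^3)$ and $a>0$ the rescaled field is
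\begin{equation}
\Phi_a(f) = a^{3-\ka} \sum_{x\in\bbZ^3} f(ax)\, \phi_x
\end{equation}
The M\"obius group of $\bbR^3\cup\{\infty\}$ is generated by isometries, dilations, and the inversion $x\to x/|x|^2$. For $g$ in this group let $|g'(x)|$ be its local scale factor. If $g(\infty)$ is not in the support of $f$, then
\begin{equation}
f_g(x) = |g'(x)|^{3-\ka} f(g(x))
\end{equation}
is again in $C_c^\infty(\bbR^3)$.

\begin{thm} \label{main}
There are $\ep_0,\la_0>0$ such that for each $0<\ep<\ep_0$ there is a random tempered distribution $\Phi$ on $\bbR^3$ with the following properties.
\begin{enumerate}
\item For each $0<\la<\la_0$ there is a value $\mu=\mu_c(\la,\ep)$ at which (\ref{ham}) has a unique Gibbs measure and infinite susceptibility. In this measure $\Phi_a(f)\to\Phi(f)$ as $a\to0$, in law and with all moments, for every real $f\in C_c^\infty$. The limit does not depend on $\la$.
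\item $\Phi(f_g)$ and $\Phi(f)$ have the same law for every M\"obius transformation $g$ and every real $f\in C_c^\infty$ whose support does not contain $g(\infty)$.
\item $\Phi$ is reflection positive, and mixing under translations.
\item $\Phi$ is not Gaussian. Its covariance is $C$ times a constant $1+\cO(\sqrt\ep)$. For fixed real $f_1,\dots,f_4\in C_c^\infty$ the joint cumulant of the $\Phi(f_i)$ is, as $\ep\to0$,
\begin{equation} \label{cumulant}
-\frac{4\pi^2}{3}\,\ep\, \Big( \int \prod_{i=1}^4 (Cf_i)(x)\,dx + o(1) \Big)
\end{equation}
\end{enumerate}
\end{thm}

\re By linearity parts 1 and 2 also hold for joint laws. For the moments, regarded as distributions, part 2 says that
\begin{equation}
\langle \Phi(x_1)\cdots\Phi(x_k)\rangle = \prod_{i=1}^k |g'(x_i)|^{\ka}\ \langle \Phi(g x_1)\cdots\Phi(g x_k)\rangle
\end{equation}
The integral in (\ref{cumulant}) is positive for nonzero $f_i\geq0$ with disjoint supports, so the interaction is not a contact term. The theorem gives a measure with the symmetry and positivity properties in Conjectures 1, 3, and 4 of \cite{Abd18}, as a lattice limit of the kind in the first part of Conjecture 5. We obtain the same measure from a continuum model with a cutoff covariance. We do not treat the particular cutoffs of Conjecture 1, nor composite fields.
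\bigskip

The proof has three main steps. First we multiply the field by $s\approx\la^{1/4}$, so that the potential is of order one and the fluctuations are of order $s$. With a suitable norm the RG map is then smooth in $s$ down to $s=0$, and the fixed point is found by a bifurcation argument. Second, a test function enters as a perturbation confined to one block. Its even part decays under the flow faster than the inverse of the length scale, which is enough to remove the infrared cutoff from the conformal Ward identity. Third, the ultraviolet cutoff contributes to this identity a local term with an affine coefficient, and we show that the flow drives this term to zero.

Section \ref{prelim} contains definitions and basic estimates, and section \ref{rg} the analysis of one RG step. The fixed point and its stable manifold are constructed in section \ref{flow}, and local perturbations are studied in section \ref{sources}. Section \ref{lattice} applies these results to the lattice model. In section \ref{conformal} we prove conformal invariance and finish the proof of theorem \ref{main}.

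\section{Preliminaries} \label{prelim}

We choose in turn a large odd integer $L$, a large number $A$, small numbers $r$ and $\de$, a large odd integer $\ell$, and finally $\ep_0$ and $\la_0$. From now on the constants implied by $\cO(\cdot)$ are absolute. Constants written $c$ may depend on $L,A,r,\de$. Unless we say otherwise they do not depend on $\ep$, $\la$, the volume, or the number of RG steps.

\subsection{multiscale decomposition}

Fix a nonzero smooth radial function $\ga\geq0$ supported in $|x|<1/8$, with $\hat\ga\geq0$. Normalize it by a factor depending continuously on $\ep\geq0$ so that $\int_0^\infty l^{\al-1}\hat\ga(lp)\,dl=|p|^{-\al}$. Put
\begin{equation}
\ga_l(x)=l^{-2\ka}\ga(x/l) \hs C_{a,a'}=\int_a^{a'}\ga_l\,\frac{dl}{l} \hs \Ga=C_{1,L}
\end{equation}
Then $C=C_{0,\infty}$ and $C_{L^j,L^{j+1}}(x)=L^{-2\ka j}\Ga(x/L^j)$. Since $\hat\ga$ is analytic, $\hat\Ga$ is everywhere positive.

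Call a translation invariant covariance on $\bbR^3$ {\em admissible} if it vanishes for $|x|\geq L/8$ and its Fourier transform lies between $0$ and $c_L(1+|p|)^{-20}$. The constant $c_L$ depends only on $L$, and is large enough to cover $\Ga$ and the covariances in the next lemma. A Gaussian field with an admissible covariance has $C^4$ samples. On a torus all covariances are periodized.

\begin{lem} \label{decomp}
Let $\ell$ be sufficiently large and $\ell_j=\ell L^j$. There are even functions $G_j$ on $\bbZ^3$, admissible covariances $\Ga'_j$, and a constant $c_1$ depending only on $L$, such that
\begin{enumerate}
\item $G_j(x)=0$ for $|x|\geq\ell_j/8$, and for $x\in\bbZ^3$
\begin{equation}
G_{j+1}(x)=G_j(x)+\ell_j^{-2\ka}\,\Ga_j(x/\ell_j) \hs \Ga_j=(1-c_1\ell_j^{-1})\Ga+\ell_j^{-1}\Ga'_j
\end{equation}
\item $0<\hat G_j\leq c\,\ell_j^\al$. As $j\to\infty$ we have $1/\hat G_j\to1/\hat G$ uniformly, while $G_j\to G$ and $\ell_j^{-\al}\hat G_j(p/\ell_j)\to\hat C_{0,1}(p)$ pointwise.
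\end{enumerate}
Also $G(x)/C(x)\to1$ as $|x|\to\infty$.
\end{lem}

The proof is in appendix \ref{app}. This differs from the finite range decompositions of \cite{BGM04}, \cite{Mit16} in that all the fields but the first live on the continuum. Hence a single RG map will serve for both lattice and continuum models.

\subsection{RG transformation}

Fields are complex valued $C^4$ functions. A density $\cZ$ on the torus of side $LM$ is transformed to a density on the torus of side $M$ by
\begin{equation} \label{step}
\cZ'(\phi)=\bbE\,\cZ(S\phi+\eta) \hs (S\phi)(x)=\si L^{-3/4}\phi(x/L) \hs \eta=s\zeta+s'\zeta'+h
\end{equation}
Here $\zeta,\zeta'$ are independent real centered Gaussian fields. The covariance of $\zeta$ is $\Ga$ and that of $\zeta'$ is any admissible covariance. The parameters $1\leq\si\leq2$ and $s,s'$ are real, and $h$ is a given field. The term $s'\zeta'$ will carry lattice corrections and $h$ will carry test functions.

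The main case is $s'=0$ and $\si=\si(s)$, where
\begin{equation} \label{bdef}
\si(s)^4=1+bs^4 \hs b=36\Big(\int\Ga^2+2\sum_{k\geq1}L^{-3k/2}\int\Ga(x)\Ga(x/L^k)\,dx\Big)
\end{equation}
Note that $c^{-1}\leq b\leq c$. Define $s_*>0$ by
\begin{equation} \label{sstar}
b s_*^4=L^\ep-1
\end{equation}
For $s=s_*$ the map $S$ is the canonical scaling $L^{-\ka}\phi(x/L)$.

\subsection{local expansion}

Let $\La$ be $\bbR^3$ or a torus of large integer side. A {\em block} is a closed unit cube centered at an integer point, and $B_0$ is the block at the origin. A {\em polymer} $X$ is a finite union of blocks, and $|X|$ is its volume. Differences of polymers are taken as sets of blocks. Blocks with a common point count as connected. A {\em small set} is a connected polymer with $|X|\leq32$. We write $\bar X$ for the smallest polymer $U$ with $X\subset LU$.

A connected $X$ is covered by a walk through at most $2|X|$ blocks. Cut the walk into pieces of at most $L$ blocks. Each piece contributes at most 8 blocks to $\bar X$, so for $L>64$
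\begin{equation} \label{geom}
|\bar X|\leq 8+\tfrac14|X|
\end{equation}
Moreover $|\bar X|\leq8$ if $X$ is small, and $|\bar X|\leq|X|/2$ if $X$ is connected and not small.

A {\em state} is a triple $\om=(u,m,K)$. Here $u,m$ are complex functions on blocks. For each connected polymer $X$ the activity $K(X,\phi)$ depends only on the restriction of $\phi$ to $X$, and is entire on every finite dimensional space of fields. We extend $K$ to all polymers as a product over components, with $K(\emptyset)=1$. Put
\begin{equation}
V(X,\phi)=\sum_{B\subset X}\int_B\big(u(B)\phi^4+m(B)\phi^2\big) \hs I(X,\phi)=e^{-V(X,\phi)}
\end{equation}
On a torus the state represents the density
\begin{equation}
Z(\om,\phi)=\sum_X I(\La-X,\phi)\,K(X,\phi)
\end{equation}
We work near the state $\oo=(1,0,0)$, whose potential is $V^\circ(X,\phi)=\int_X\phi^4$.

Replacing $K(X,\phi)$ by $K(X,-\phi)$ is a linear involution on states, and $\om=\om^e+\om^o$ is the corresponding splitting into {\em even} and {\em odd} parts. A state is {\em invariant} if it is unchanged by integer translations acting on polymers and fields. {\em Reflection} means the action of $x\to-x$. A state is {\em localized} if $u,m$ vanish on all blocks but $B_0$, and $K(X)=0$ for connected $X$ not containing $B_0$.

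\subsection{norms}

For any bounded measurable set $X$ define
\begin{equation}
\begin{split}
\|\phi\|_X^2&=\sum_{|\beta|\leq4}\int_X|\pa^\beta\phi|^2 \\
W(X,\phi)&=\exp\Big(\|\phi\|_X^2-2\int_X|\phi|^2+\int_X|\im\phi|^6\Big) \\
\hat W(X,\phi)&=W(X,\phi)\,e^{-\frac12\|\phi\|_X^2}
\end{split}
\end{equation}
Both weights are multiplicative in $X$. The weight $W$ decays in the relevant quantity $\int|\phi|^2$ and grows only in irrelevant ones, so it improves under scaling. We also write $\|\phi\|=\sup_B\|\phi\|_B$. By the Sobolev inequality $\cO(1)\|\phi\|_B$ bounds the $C^2$ norm of $\phi$ on $B$ and the $L^6(B)$ norms of its third derivatives.

The norm of a state is
\begin{equation}
\|\om\|=\max\big\{A\|u\|_\infty,\ A\|m\|_\infty,\ \|K\|\big\} \hs \|K\|=\sup_{X,\phi}\ A^{|X|}\,\frac{|K(X,\phi)|}{W(X,\phi)}
\end{equation}
with $X$ connected. States of finite norm form a Banach space. The stronger norm $\|\cdot\|_+$ is defined with $A^{2|X|}$ in place of $A^{|X|}$. We denote by $\cB$ the real Banach space of states which are invariant, reflection invariant, even, and real on real fields.

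\subsection{estimates}

\begin{lem} \label{weights} Let $L$ be sufficiently large and $\psi=S\phi$.
\begin{enumerate}
\item If $|u-1|\leq1/2$ and $|m|\leq1$, then for bounded measurable $X$
\begin{equation} \label{w1}
\Big|\exp\Big(-\int_X(u\phi^4+m\phi^2)\Big)\Big|\leq e^{\cO(1)|X|}\,\hat W(X,\phi)
\end{equation}
\item If $\eta$ is any field with $|\im\eta|\leq1$ on $X$, then
\begin{equation} \label{w2}
W(X,\psi+\eta)\leq e^{32|X|+2\|\eta\|_X^2}\ \hat W(X/L,\phi)
\end{equation}
\item If $X$ is small, $U=\bar X$, and $x_0\in X$, then
\begin{equation} \label{w3}
\|\psi\|_X\leq\cO(L^{-3/4})\|\phi\|_U \hs \|\psi-\psi(x_0)\|_X\leq\cO(L^{-7/4})\|\phi\|_U
\end{equation}
If also $|U|=1$ and $x_X$ is the center of the smallest coordinate box containing $X$, then
\begin{equation} \label{w4}
\|\psi-\psi(x_X)-(x-x_X)\cdot\nabla\psi(x_X)\|_X\leq\cO(L^{-11/4})\|\phi\|_U
\end{equation}
\end{enumerate}
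\end{lem}

\pr By homogeneity $\mathrm{Re}(uz^4)\geq\frac14|z|^4-\cO(1)|\im z|^4$ for complex $z$. Hence
\begin{equation} \label{pointwise}
-\mathrm{Re}(uz^4+mz^2)\leq\cO(1)(1+|\im z|^4)-8|z|^2
\end{equation}
which gives (\ref{w1}). For (\ref{w2}) we use the inequalities
\begin{equation}
\begin{split}
&|\pa^\beta(\psi+\eta)|^2\leq2|\pa^\beta\psi|^2+2|\pa^\beta\eta|^2 \hs -|\psi+\eta|^2\leq-\tfrac12|\psi|^2+|\eta|^2 \\
&|\im(\psi+\eta)|^6\leq32|\im\psi|^6+32
\end{split}
\end{equation}
and then the identities
\begin{equation} \label{scaling}
\int_X|\pa^\beta\psi|^2=\si^2L^{\frac32-2|\beta|}\int_{X/L}|\pa^\beta\phi|^2 \hs \int_X|\im\psi|^6=\si^6L^{-\frac32}\int_{X/L}|\im\phi|^6
\end{equation}
For the last part, $|\pa^\beta\psi|\leq\cO(L^{-3/4-|\beta|})\|\phi\|_U$ on $LU$ when $|\beta|\leq2$. When $|\beta|=3,4$ the $L^2(X)$ norm of $\pa^\beta\psi$ is $\cO(L^{-13/4})\|\phi\|_U$. This follows from (\ref{scaling}), using for $|\beta|=3$ the $L^6$ bound and H\"older's inequality on $X/L$. Now apply Taylor's formula, in $X$ for (\ref{w3}) and in the cube $LU$ for (\ref{w4}).
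\eop

Next let $Y_B\geq0$ be functions of the restrictions to $B$ of Gaussian fields of range at most $L/8$. Sort the blocks into $p=L^3$ classes by their position modulo $L$. Within a class the $Y_B$ are independent, so H\"older's inequality gives
\begin{equation} \label{holder}
\bbE\prod_{B\subset X}Y_B\leq\prod_{B\subset X}(\bbE\, Y_B^p)^{1/p}
\end{equation}
For a centered Gaussian field $\bbE\exp(t\|\zeta\|_B^2)\leq(1-2t\,\bbE\|\zeta\|_B^2)^{-1/2}$ if $t>0$ is small. So there is a $t_L>0$ such that for every admissible covariance
\begin{equation} \label{gauss}
\bbE\exp(t_L\|\zeta\|_X^2)\leq2^{|X|}
\end{equation}

Finally we need the logarithm of a density at small fields.

\begin{lem} \label{cluster}
Let $A$ be sufficiently large. For $\|\om-\oo\|<1$ and $\|\phi\|<1$ we have on a torus
\begin{equation}
Z(\om,\phi)=\exp\Big(\sum_{U\ {\rm connected}}H(U,\om,\phi)\Big)
\end{equation}
The function $H(U,\om,\phi)$ is analytic, depends only on the data in $U$ by a formula independent of $\La$, and satisfies $H(U,\om^e-\om^o,-\phi)=H(U,\om,\phi)$. For each block $B$, on a torus or on $\bbR^3$,
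\begin{equation} \label{Hbound}
\sum_{U\supset B}e^{|U|}\sup_{\om,\phi}|H(U,\om,\phi)|\leq\cO(1)
\end{equation}
\end{lem}

\pr The product $e^{V(\La)}Z$ is the partition function of a gas of non-touching polymers with activities $e^{V(X)}K(X)$. These are bounded by $(\cO(1)/A)^{|X|}$. For large $A$ the Koteck\'y--Preiss theorem \cite{KoPr86} expands its logarithm in clusters, with absolute convergence even after inserting the factor $e^{|U|}$ for a cluster of support $U$. Let $H(U)$ be the sum of the clusters of support $U$, with $-V(U)$ added if $|U|=1$.
\eop

\section{Analysis of the RG transformation} \label{rg}

\subsection{the map on states}

We now express (\ref{step}) as a map on states. For a small set $X$ and a constant field $z$ write
\begin{equation}
e^{V^\circ(X,z)}K(X,z)=\sum_k a_k(X)z^k \hs \bar a_k(B)=\sum_{X\ {\rm small},\ X\supset B}\frac{a_k(X)}{|X|}
\end{equation}
By Cauchy's bound $|a_k(X)|\leq\cO(1)A^{-|X|}\|K\|$ for $k\leq4$. For a block $B'$ of the next scale let $\tilde u$ and $\tilde m$ be constant on $LB'$, and equal there to the averages of $u-\bar a_4$ and $m-\bar a_2$ over $LB'$. These couplings define $\tilde V$ and $\tilde I$. The new couplings are
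\begin{equation} \label{newum}
u'(B')=\si^4\tilde u \hs m'(B')=\si^2L^{3/2}\tilde m
\end{equation}
so that $I'(U,\phi)=\tilde I(LU,\psi)$. Here and below $\psi=S\phi$. For blocks $B$ and small sets $X$ put
\begin{equation}
\begin{split}
\de I(B)&=I(B,\psi+\eta)-\tilde I(B,\psi) \\
J(X,\psi)&=-a_0(X)-\frac{a_2(X)}{|X|}\int_X\psi^2+1_{|X|=1}\,\bar a_2(X)\int_X\psi^2
\end{split}
\end{equation}
The quadratic terms cancel in the sum over $X$. Thus on a torus
\begin{equation}
\sum_X J(X,\psi)=-\cE(\om) \hs \cE(\om)=\sum_{X\ {\rm small}}K(X,0)
\end{equation}

Multiply $Z(\om,\psi+\eta)$ by $1=e^{\cE}\prod_X(1+(e^{J(X)}-1))$, write $I=\tilde I+\de I$ on each block, and expand. We collect the terms into
\begin{equation} \label{kdef}
k(U,\phi,\eta)=\sum_{X,Y,\cX}\tilde I(LU-(X\cup Y),\psi)\ K(X,\psi+\eta)\prod_{B\subset Y}\de I(B)\prod_{X'\in\cX}\big(e^{J(X',\psi)}-1\big)
\end{equation}
Here $X,Y$ are polymers with no common block and $\cX$ is a set of small sets. The sum is restricted by $\bar X_{\rm tot}=U$, where $X_{\rm tot}$ is the union of $X$, $Y$, and the members of $\cX$. Define
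\begin{equation}
K'(U,\phi)=\bbE\,k(U,\phi,\eta) \hs R(\om,h)=(u',m',K')
\end{equation}
The sum (\ref{kdef}) factors over the components of $U$. So does its expectation, since the components of $LU$ are at least $L$ apart. Hence on a torus
\begin{equation} \label{identity}
\bbE\,Z(\om,S\phi+\eta)=e^{\cE(\om)}\,Z(R(\om,h),\phi)
\end{equation}

The same formulas define $R$ on $\bbR^3$. The map is {\em local}: the new data in $U$ depend only on $h$ and the old data in $LU$, and on the activities of small sets sharing a block with $LU$. It commutes with translations by $L\bbZ^3$ (which become integer translations), with reflection, with complex conjugation, and with a simultaneous change of sign of $\om^o$ and $h$.

\subsection{smoothness}

\begin{thm} \label{smooth}
Let $A$ be sufficiently large, $r$ sufficiently small, and then $|s|,|s'|$ sufficiently small. For $\|\om-\oo\|<r$ and $\|h\|<r$ we have $\|K'\|_+\leq1$. As a map into the space with norm $\|\cdot\|_+$, $R$ is analytic in $(\om,h)$ and smooth in $(\om,h,\si,s,s')$. On the ball of radius $r/2$ each derivative is bounded uniformly in $\La$, $\ep$, and the covariance of $\zeta'$.
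\end{thm}

\pr We first bound the factors in (\ref{kdef}) for a fixed field $\eta$ with $|\im\eta|\leq1$ on $LU$. Let $X$ have $n_X$ components. By (\ref{w1}) and (\ref{w2})
\begin{equation}
\begin{split}
|\tilde I(B,\psi)|&\leq\cO(1)\,\hat W(B/L,\phi) \\
|K(X,\psi+\eta)|&\leq r^{n_X}A^{-|X|}e^{32|X|+2\|\eta\|_X^2}\,\hat W(X/L,\phi)
\end{split}
\end{equation}

Next $\de I(B)=F(1)-F(0)$, where $F(\tau)=\exp(-V_\tau(B,\psi+\tau\eta))$ and $V_\tau=\tilde V+\tau(V-\tilde V)$. Let $\tau_0$ be a small absolute multiple of $(r+\|\eta\|_B)^{-1}$. For complex $|\tau|\leq\tau_0$ lemma \ref{weights} applies and gives $|F(\tau)|\leq\cO(1)\hat W(B/L,\phi)$. If $\tau_0\geq1$ we use the Schwarz lemma, and otherwise we bound $F(1)$ and $F(0)$ separately. In either case
\begin{equation}
|\de I(B)|\leq\cO(1)(r+\|\eta\|_B)\,e^{2\|\eta\|_B^2}\,\hat W(B/L,\phi)\leq\cO(r)\,e^{\|\eta\|_B^2/r^2}\,\hat W(B/L,\phi)
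\end{equation}

For the last factor we have $|J(X',\psi)|\leq\cO(r)(1+\int_{X'}|\psi|^2)$ and $|e^J-1|\leq\sqrt r\,e^{|J|/\sqrt r}$. A block lies in $\cO(1)$ small sets, so by (\ref{scaling}) and for $r$ small
\begin{equation}
\prod_{X'\in\cX}|e^{J(X',\psi)}-1|\leq r^{|\cX|/2}\exp\big(|U|+\tfrac14\|\phi\|_U^2\big)
\end{equation}

Let $n=n_X+|Y|+|\cX|$. Then $|U|\leq8n+|X|/4$ by (\ref{geom}), so $r\leq A^{-64}$ implies $r^{n/2}A^{-|X|}\leq A^{-4|U|}$. There are at most $e^{\cO(L^3)|U|}$ terms in (\ref{kdef}). Therefore
\begin{equation} \label{kbound}
|k(U,\phi,\eta)|\leq e^{\cO(L^3)|U|}A^{-4|U|}\ e^{\|\eta\|_{LU}^2/r^2}\ W(U,\phi)\,e^{-\frac14\|\phi\|_U^2}
\end{equation}
Now take $\eta=s\zeta+s'\zeta'+h$. By (\ref{gauss}) we have $\bbE\exp(4\|\eta\|_{LU}^2/r^2)\leq e^{\cO(L^3)|U|}$ for $s,s'$ small. This gives $\|K'\|_+\leq1$ for large $A$. Each $K'(U,\phi)$ is analytic in $(\om,h,\phi)$, and a bounded pointwise analytic map into a space with a supremum norm is analytic.

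It remains to treat $\si,s,s'$. The function $k$ depends on $\si$ only through $\si\phi$. In (\ref{kbound}) replace $\phi$ by $(1+\tau_1)\phi$ and $\eta$ by $\eta+\tau_2\zeta+\tau_3\zeta'$, where the $\tau_i$ are complex and
\begin{equation}
|\tau_1|\leq(1+\|\phi\|_U)^{-6} \hs |\tau_2|,|\tau_3|\leq r\,(1+\|\zeta\|_{LU}+\|\zeta'\|_{LU})^{-1}
\end{equation}
Since $\int_U|\phi|^6\leq\cO(1)\|\phi\|_U^6$, the bound changes only by a factor $\cO(1)$ and by doubling $\|\eta\|_{LU}^2$. By Cauchy's bound a derivative of any order in $\si,s,s'$ then costs a polynomial in $\|\phi\|_U,\|\zeta\|_{LU},\|\zeta'\|_{LU}$. Powers of $\|\phi\|_U$ are absorbed by the last factor in (\ref{kbound}). The others are absorbed in the expectation by the Schwarz inequality and (\ref{gauss}). So all these derivatives are bounded in $\|\cdot\|_+$, and Cauchy's bound in $(\om,h)$ gives the mixed derivatives.
\eop

\subsection{the linearization}

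Let $T$ be the derivative of $R$ in $\om$ at $\om=\oo$, $h=0$, $\si=1$, $s=s'=0$. It does not depend on $\ep$. In this subsection $\om=(u,m,K)$ denotes a tangent vector and $T\om=(u',m',K')$. The couplings $u',m'$ are given by (\ref{newum}). Only terms with one small factor survive in (\ref{kdef}). So with $F_X(\psi)=e^{V^\circ(X,\psi)}K(X,\psi)$, and $J(X)=0$ for $X$ not small,
\begin{equation} \label{linear}
K'(U,\phi)=e^{-V^\circ(U,\phi)}\Big[\sum_{X\ {\rm connected},\ \bar X=U}\big(F_X(\psi)+J(X,\psi)\big)+1_{|U|=1}(\tilde V-V)(LU,\psi)\Big]
\end{equation}

\begin{lem} \label{contract} Let $A$ be sufficiently large depending on $L$.
\begin{enumerate}
\item If $\om$ is localized, then so is $T\om$, and $\|T\om\|\leq\cO(L^{-3/4})\|\om\|$. If $\om$ is also even, then $\|T\om\|\leq\cO(L^{-3/2})\|\om\|$.
\item If $\om$ is invariant and even, then
\begin{equation} \label{triangle}
T\om=\big(u-\bar a_4,\ L^{3/2}(m-\bar a_2),\ \cL K\big)
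\end{equation}
with $\|\cL K\|\leq\cO(L^{1/2})\|K\|$. If $K$ is also reflection invariant, then $\|\cL K\|\leq\cO(L^{-1/2})\|K\|$.
\end{enumerate}
\end{lem}

\pr We normalize by $\|\om\|=1$ in the first part and $\|K\|=1$ in the second. If $X$ is not small then $|X|\geq2|U|$. By lemma \ref{weights} these $X$ contribute at most $e^{\cO(L^3)|U|}A^{-2|U|}W(U,\phi)$ to (\ref{linear}). This has norm less than $L^{-2}$ for large $A$.

In the remaining terms $|U|\leq8$. Say that a term $F$ in the bracket has {\em size} $\theta$ if
\begin{equation}
|e^{-V^\circ(U,\phi)}F|\leq\cO(1)\,\theta\,A^{-|U|}\,W(U,\phi)
\end{equation}
By (\ref{w1}) this holds if $|F|\leq\cO(1)\theta A^{-|U|}\|\phi\|_U^k$ with $k\leq6$.

For small $X$ let $F_{X,k}$ be the homogeneous part of $F_X$ of degree $k$. For $k\leq6$ the associated symmetric multilinear form has norm $\cO(1)A^{-|X|}$ with respect to $\|\cdot\|_X$. For $1\leq p\leq6$ we have
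\begin{equation}
\Big|e^{-V^\circ(X,\psi)}\Big(F_X(\psi)-\sum_{k<p}F_{X,k}(\psi)\Big)\Big|\leq\cO(1)A^{-|X|}\,\|\psi\|_X^p\,W(X,\psi)
\end{equation}
Indeed for $\|\psi\|_X\leq1$ this is Cauchy's bound, and otherwise we bound each term separately, using (\ref{w1}) in both cases. Multiply by $\exp(-V^\circ(U\setminus(X/L),\phi))$ and apply (\ref{w1}) to this factor. Then use (\ref{w2}), (\ref{w3}), and $|U|\leq|X|$. We find that
\begin{equation} \label{remainder}
F_X-\sum_{k<p}F_{X,k} \quad\textrm{has size}\quad L^{-3p/4}
\end{equation}

Suppose $\om$ is localized. Only $\cO(1)$ small sets contribute, all with $\bar X=B_0$. By (\ref{remainder}) the term $F_X-a_0(X)$ has size $L^{-3/4}$, or $L^{-3/2}$ if $K$ is even. The quadratic terms in $J$ and the term $V(B_0,\psi)$ have size $L^{-3/2}$ by (\ref{w3}). The averaging in (\ref{newum}) gives $A|u'|\leq\cO(L^{-3})$ and $A|m'|\leq\cO(L^{-3/2})$, and so $\tilde V(LB_0,\psi)=V'(B_0,\phi)$ has size $L^{-3/2}$ as well. This proves the first part.

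Suppose $\om$ is invariant and even. Then $\tilde V-V=-\int(\bar a_4\psi^4+\bar a_2\psi^2)$, whose quadratic term cancels the last term of $J$. So $K'$ depends only on $K$. For $k=2,4$ let
\begin{equation}
P_{X,k}(\psi)=F_{X,k}(\psi)-\frac{a_k(X)}{|X|}\int_X\psi^k
\end{equation}
These vanish on constants. By (\ref{w3}) $P_{X,2}$ has size $L^{-5/2}$ and $P_{X,4}$ has size $L^{-4}$. Each of the $\cO(L^3)$ small sets with $\bar X=U$ contributes $P_{X,2}+P_{X,4}$ and a remainder of size $L^{-9/2}$. What is left of the bracket is
\begin{equation}
\sum_{X\ {\rm small},\ \bar X=U}\frac{a_4(X)}{|X|}\int_X\psi^4\ -\ 1_{|U|=1}\sum_{X\ {\rm small}}\frac{a_4(X)}{|X|}\int_{X\cap LU}\psi^4
\end{equation}
Here the sets with $|\bar X|=1$ cancel. There remain $\cO(L^2)$ terms of size $L^{-3}$. Altogether $\|\cL K\|\leq\cO(L^{1/2})$, and everything but the terms $P_{X,2}$ is $\cO(L^{-1})$.

Finally let $K$ be reflection invariant. If $|U|>1$ only $\cO(L^2)$ small sets have $\bar X=U$, and the bound $\cO(L^{-1/2})$ follows. If $|U|=1$, regard $P_{X,2}$ as a bilinear form. By (\ref{w4})
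\begin{equation}
P_{X,2}(\psi)=2\,\psi(x_X)\,\nabla\psi(x_X)\cdot P_{X,2}(1,x-x_X)+\ \textrm{terms of size } L^{-7/2}
\end{equation}
The map $x\to2x_X-x$ is the reflection followed by an integer translation. It takes $X$ to a small set in $LU$ with the same center and the opposite value of $P_{X,2}(1,x-x_X)$. So the first terms cancel in the sum over $X$, and the rest is $\cO(L^{-1/2})$.
\eop

Write $dR$ for the derivative in $\om$. By theorem \ref{smooth} we can take $\de<r/2$ so small that
\begin{equation} \label{close}
\|dR-T\|\leq L^{-3} \hs \textrm{if}\quad \|\om-\oo\|,\ \|h\|,\ \si-1,\ |s|,\ |s'|\ \leq\ \de
\end{equation}

\subsection{finite and infinite volume} \label{volume}

Consider $N$ steps with $h=0$, starting either on $\bbR^3$ or on the torus of side $ML^N$. Connected polymers on the torus with $|X|\leq M/10$ can be identified with polymers in $\bbR^3$. Suppose the two initial states are invariant, agree on these polymers, and lie within $\de/2$ of $\oo$. Suppose also that the orbit on $\bbR^3$ stays within $\de/2$ of $\oo$.

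By locality the states after $j$ steps agree for $|X|\leq ML^{-3j}/10$. On larger polymers the bound $\|K'\|_+\leq1$ gives $A^{|X|}|K'(X)|\leq A^{-|X|}W(X)$. By induction the torus orbit also stays within $\de/2$ of $\oo$, provided $M$ is large depending on $N$. We always take $M$ this large.

\section{The stable manifold} \label{flow}

In this section $h=0$ and all states are in the space $\cB$ over $\bbR^3$. We write $R_s$ for the map with parameters $(\si(s),s,0)$. It is even in $s$, and
\begin{equation} \label{trivial}
R_0(u,m,0)=(u,L^{3/2}m,0)
\end{equation}
On $\cB$ the linearization has the triangular form (\ref{triangle}) with $\|\cL\|\leq1/8$.

\subsection{the fixed point}

The implicit function theorem solves the last two components of the fixed point equation. After decreasing $\de$ we get, for $A|u-1|<\de$ and $s$ small, smooth functions $\om(u,s)=(u,m(u,s),K(u,s))$ and $\beta(u,s)$ with
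\begin{equation} \label{curve}
R_s(\om(u,s))=\om(u,s)+(\beta(u,s),0,0)
\end{equation}
They are even in $s$, with derivatives bounded uniformly in $\ep$. By (\ref{trivial}) the functions $m,K,\beta$ vanish at $s=0$. We compute $\beta$ by comparing the flow with ordinary perturbation theory, which avoids any explicit formula for $K(u,s)$.

\begin{lem} \label{beta}
The function $\beta(u,s)-bs^4u(1-u)$ and its $u$ derivative are bounded by $cs^6$.
\end{lem}

\pr Put $t=s^2$ and let $t\beta_1(u)+t^2\beta_2(u)$ be the start of the Taylor expansion of $\beta$. It suffices to show that $\beta_1=0$ and $\beta_2=bu(1-u)$. Dots will stand for higher orders in $t$.

For an invariant state and a small constant field $z$, the limit of $-|\La|^{-1}\log Z(\om,z)$ is $-\sum_{U\supset B_0}H(U,\om,z)/|U|$. Let $p_2(\om),p_4(\om)$ be the coefficients of $z^2,z^4$ in this sum. They are analytic in $\om$, with $p_2(u,m,0)=m$ and $p_4(u,m,0)=u$.

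Let $D_j(x)=\sum_{i<j}L^{-3i/2}\Ga(x/L^i)$ and
\begin{equation}
\om_0=(u,\,-6utD_\infty(0),\,0) \hs \om_j=R_s^j(\om_0)=(u,0,0)+t\om_j^{(1)}+t^2\om_j^{(2)}+\dots
\end{equation}
For each $j$ this is defined for $s$ near zero. Let $P(z)=uz^4-6utD_\infty(0)z^2$. On a torus (\ref{identity}) shows that $Z(\om_j,z)$ is a constant times $\bbE\exp(-\int P(y+s\xi))$. Here $y=\si^jL^{-3j/4}z$, the volume of integration is $L^{3j}$ times larger, and $\xi$ is Gaussian with covariance $D_j$ up to terms of order $t^2$.

We expand the logarithm in cumulants. Up to a constant and terms of order $t^3$, the mean of $P(y+s\xi)$ is $\bar P(y)=uy^4+td_jy^2$, where $d_j=-6uL^{-3j/2}D_\infty(0)$. Its covariance is $t\bar P'(y)^2D_j+\frac12t^2\bar P''(y)^2D_j^2+\dots$. The third cumulant begins with a multiple of $t^2y^8$, and the higher ones are of order $t^3$. Hence
\begin{equation} \label{pert}
\begin{split}
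p_2(\om_j)&=-6uD_\infty(0)\,t+\dots \\
p_4(\om_j)&=u+t^2\Big(jbu-36u^2\int D_j^2-8ud_j\int D_j\Big)+\dots
\end{split}
\end{equation}
These coefficients pass from the torus to $\bbR^3$. Indeed for fixed $j$ the torus quantities converge by section \ref{volume} and (\ref{Hbound}), with all $s$ derivatives uniformly bounded. Now $d_j\int D_j$ is bounded in $j$, and by (\ref{bdef}) so is $36\int D_j^2-jb$. Thus the coefficient of $t^2$ in $p_4(\om_j)$ is $jbu(1-u)$ plus a bounded term.

Next we expand the recursion. Let $T_u=dR_0(u,0,0)$. By (\ref{trivial}) and (\ref{close}) this is triangular, with diagonal entries $1$, $L^{3/2}$, and an operator of norm at most $1/4$. We have
\begin{equation}
\om^{(1)}_{j+1}=T_u\om_j^{(1)}+\rho_1 \hs \om^{(2)}_{j+1}=T_u\om_j^{(2)}+\rho_2(\om_j^{(1)})
\end{equation}
where the vector $\rho_1$ and the continuous polynomial $\rho_2$ do not depend on $j$. The first equation shows that $K_j^{(1)}$ converges. By (\ref{pert}) the first order coefficients of $p_2(\om_j)$ and $p_4(\om_j)$ do not depend on $j$. Hence $m_j^{(1)}$ converges, and $u_j^{(1)}$ converges to some $u^{(1)}$. The limit of $\om_j^{(1)}$ is a fixed point of the first equation. On comparing with (\ref{curve}) to first order we see that $\beta_1(u)=0$, and that this limit is the first order coefficient of $\om(u+tu^{(1)},s)$.

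Since $\beta_1$ vanishes identically, the second order coefficient of $\om(u+tu^{(1)},s)$ is a fixed point of the limiting second equation, up to the term $(\beta_2(u),0,0)$. Subtracting, we find that $K_j^{(2)}$ converges and that $u_{j+1}^{(2)}-u_j^{(2)}\to\beta_2(u)$. The coefficient of $t^2$ in $p_4(\om_j)$ does not involve $m_j^{(2)}$, so it is $u_j^{(2)}$ plus a bounded term. Therefore $\beta_2(u)=bu(1-u)$.
\eop

For small $s>0$ it follows that $-2bs^4\leq\pa_u\beta\leq-\frac12bs^4$, and that $\beta(\cdot,s)$ has exactly one zero, within $cs^2$ of $1$. Let $u_*$ be the zero for $s=s_*$. Then
\begin{equation}
\om_*=\om(u_*,s_*) \hs \|\om_*-\oo\|\leq cs_*^2
\end{equation}
is a fixed point of $R_{s_*}$. It is the counterpart in our coordinates of the fixed point of \cite{BMS03}.

\subsection{critical orbits}

\begin{thm} \label{stable}
There are $\de_1,\bar s>0$, independent of $\ep$, with the following property. Let $s_j\in(0,\bar s]$ converge monotonically to $s_*$. Let $R_j$ be continuous maps from the ball $\|\om-\oo\|\leq\de$ of $\cB$ into $\cB$, with $\|R_j-R_{s_j}\|\leq e_j$ and $\sum_je_j\leq\de_1$. Let $(1,m,K_0(m))\in\cB$ be continuous in $|m|<1$, with $\|K_0(m)\|\leq\de_1$. Then for some $m$ the orbit
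\begin{equation}
\om_0=(1,m,K_0(m)) \hs \om_{j+1}=R_j(\om_j)
\end{equation}
stays within $\de/2$ of $\oo$ and converges to $\om_*$.
\end{thm}

\pr We measure the distance from the curve (\ref{curve}) by
\begin{equation}
y_j=A\,(m_j-m(u_j,s_j)) \hs k_j=\|K_j-K(u_j,s_j)\|
\end{equation}
and write $\beta_j=\beta(u_j,s_j)$. The $u$ derivatives of $m(u,s)$ and $K(u,s)$ are bounded by $cs^2$. So (\ref{triangle}), (\ref{close}), and (\ref{curve}) give
\begin{equation} \label{three}
\begin{split}
|u_{j+1}-u_j-\beta_j|&\leq c\,(|y_j|+k_j+e_j) \\
k_{j+1}&\leq\tfrac14k_j+L^{-2}|y_j|+f_j \\
|y_{j+1}-L^{3/2}y_j|&\leq|y_j|+L^2k_j+f_j
\end{split}
\end{equation}
where $f_j=c\,(e_j+|s_{j+1}-s_j|+s_j^2|\beta_j|)$. The last line implies
\begin{equation} \label{back}
|y_j|\leq\tfrac14|y_{j+1}|+Lk_j+f_j
\end{equation}

Take $\de_2$ small, and then $\de_1$ and $\bar s$ much smaller, so that $f_j\leq\de_2/L^2$. Consider the box
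\begin{equation}
A|u_j-1|\leq\de/4 \hs |y_j|\leq\de_2 \hs k_j\leq\de_2/L
\end{equation}
We claim that an orbit can leave it only through the condition on $y_j$. Suppose it is in the box up to time $j$. Then $k_{j+1}<\de_2/L$ by (\ref{three}). For $i\leq j$, summing (\ref{back}) and the second line of (\ref{three}) gives $\sum_{l=i}^j(|y_l|+k_l)\leq c\,(\de_2+\sum_{l=i}^{j-1}f_l)$. Since $\sum|s_{l+1}-s_l|\leq\bar s$, the first line of (\ref{three}) now yields
\begin{equation} \label{drift}
\Big|u_{j+1}-u_i-\sum_{l=i}^j\beta_l\Big|\leq c\,\de_2+\frac12\sum_{l=i}^j|\beta_l|
\end{equation}
Suppose $A(u_{j+1}-1)>\de/4$. Let $i\geq1$ be least such that $A(u_l-1)>\de/8$ for $i\leq l\leq j+1$. One step changes $u$ by at most $c\de_2$, so $A(u_i-1)\leq\de/8+c\de_2$. Also $\beta_l<0$ for $i\leq l\leq j$, so $u_{j+1}\leq u_i+c\de_2$ by (\ref{drift}). For small $\de_2$ this is a contradiction. The lower bound on $u_{j+1}$ is the same, and the claim follows.

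Now let $m$ range over $A|m|\leq2\de_2$. If $|y_j|=\de_2$ in the box, then $y_{j+1}$ has the same sign and $|y_{j+1}|>\de_2$. So the set of $m$ whose orbit first leaves with $y_j>\de_2$ is open, and so is the set for $y_j<-\de_2$. These sets are disjoint and each contains an endpoint of the interval. Hence for some $m$ the orbit never leaves.

For this orbit let $\bar y,\bar k,\bar u$ be the upper limits of $|y_j|,k_j,|u_j-u_*|$. By lemma \ref{beta} the upper limit of $f_j$ is at most $cs_*^6\bar u$. Then (\ref{three}) and (\ref{back}) give $\bar y+\bar k\leq cs_*^6\bar u$, and the first line of (\ref{three}) gives
\begin{equation}
\bar u\leq\big(1-\tfrac12bs_*^4+cs_*^6\big)\,\bar u
\end{equation}
Thus $\bar u=\bar y=\bar k=0$.
\eop

\begin{lem} \label{dichotomy}
Let $\ep$ be sufficiently small. There is a vector $e_*\in\cB$ within $cs_*^2$ of $(0,1,0)$ with the following property. If $\om_j\to\om_*$ and $\dot\om_{j+1}=dR_{s_*}(\om_j)\dot\om_j$ in $\cB$, then either $\dot\om_j\to0$, or $\dot\om_j=t_j(e_*+o(1))$ with $|t_j|\to\infty$.
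\end{lem}

\pr The operator $T_*=dR_{s_*}(\om_*)$ is within $cs_*^2$ of $T$. So it has a simple real eigenvalue near $L^{3/2}$, with an eigenvector $e_*$ as stated, and a simple real eigenvalue $\theta$ near 1. The rest of its spectrum is in $|z|\leq1/2$. Differentiating (\ref{curve}) gives
\begin{equation}
T_*\,\pa_u\om=\pa_u\om+(\pa_u\beta,0,0)
\end{equation}
where $\pa_u\om$ is within $cs_*^2$ of $(1,0,0)$. Apply the left eigenvector for $\theta$. It takes nearly the same nonzero value on $\pa_u\om$ and on $(1,0,0)$, so $\theta-1$ has the sign of $\pa_u\beta$. Thus $\theta<1$.

Write $\dot\om_j=t_je_*+v_j$ with $v_j$ in the complementary spectral subspace. Choose an equivalent norm there in which $T_*$ is a strict contraction, and recall that $dR_{s_*}(\om_j)\to T_*$. If $|t_j|\leq\|v_j\|$ for all large $j$, then $\dot\om_j\to0$. Otherwise $|t_j|>\|v_j\|$ for some very large $j$, and this persists. From then on $|t_j|$ at least doubles at each step, and $\|v_j\|/|t_j|$ is at least halved up to an error tending to zero.
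\eop

\section{Local perturbations} \label{sources}

Let $\om_{j+1}=R_j(\om_j,0)$ be an orbit of even states within $\de/2$ of $\oo$, on $\bbR^3$ or on a torus. Each $R_j$ is a map of section \ref{rg} with parameters as in (\ref{close}), and $S_j$ is its scaling. We now add at each step a shift $h_j$ supported in the interior of $LB_0$. Put
\begin{equation}
q=L^{-2/3} \hs |{\bf h}|=\sup_j\,q^{-j}\|h_j\|
\end{equation}
The exponent is chosen so that $L^{-\ka}<q$ and $Lq^2<1$. The perturbed orbit is $\om_j+\chi_j$, where
\begin{equation} \label{chi}
\chi_0=0 \hs \chi_{j+1}=R_j(\om_j+\chi_j,h_j)-R_j(\om_j,0)
\end{equation}

\begin{lem} \label{defect}
For $|{\bf h}|$ sufficiently small the $\chi_j$ are localized and analytic in ${\bf h}$, and
\begin{equation}
\|\chi_j^o\|\leq c\,|{\bf h}|\,q^j \hs \|\chi_j^e\|\leq c\,|{\bf h}|^2q^{2j}
\end{equation}
\end{lem}

\pr A small set containing $B_0$ lies in $LB_0$. So by locality $\chi_{j+1}$ is localized if $\chi_j$ is. As functions of the pair $(\chi_j^o,h_j)$, the part $\chi_{j+1}^o$ is odd and the part $\chi_{j+1}^e$ is even. By lemma \ref{contract} and (\ref{close})
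\begin{equation} \label{diagonal}
\|\pa\chi^o_{j+1}/\pa\chi^o_j\|\leq q/4 \hs \|\pa\chi^e_{j+1}/\pa\chi^e_j\|\leq q^2/4
\end{equation}
With the bounds of theorem \ref{smooth} this gives
\begin{equation}
\|\chi_{j+1}^o\|\leq\frac q4\|\chi_j^o\|+c\|h_j\| \hs \|\chi_{j+1}^e\|\leq\frac{q^2}4\|\chi_j^e\|+c\,(\|\chi_j^o\|+\|h_j\|)^2
\end{equation}
The bounds follow by induction, and they keep $\om_j+\chi_j$ within $\de$ of $\oo$.
\eop

On a torus let $S^{(j)}=S_0\cdots S_{j-1}$, and let $\cZ$ be the convolution of $Z(\om_0,\cdot)$ with the Gaussian fields of the first $N$ steps. Apply (\ref{identity}) to both orbits, and then lemma \ref{cluster}. For $\|\phi\|<1$ we get
\begin{equation} \label{ratio}
\log\frac{\cZ\big(\sum_{j<N}S^{(j)}h_j+S^{(N)}\phi\big)}{\cZ\big(S^{(N)}\phi\big)}=\sum_{j<N}\cE(\chi_j)+\cH_N(\phi)
\end{equation}
where $\cH_N(\phi)=\sum_{U\supset B_0}\cH_N(U,\phi)$ and
\begin{equation}
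\cH_N(U,\phi)=H(U,\om_N+\chi_N,\phi)-H(U,\om_N,\phi)
\end{equation}
The linear functional $\cE$ vanishes on odd states, so $|\cE(\chi_j)|\leq cq^{2j}$. Changing the sign of $\phi$ in $\cH_N$ is the same as changing the sign of $\chi_N^o$. So (\ref{Hbound}) and Cauchy's bound give
\begin{equation} \label{last}
\begin{split}
\sum_{U\supset B_0}e^{|U|}\sup_\phi|\cH_N(U,\phi)|&\leq cq^N \\
\sum_{U\supset B_0}e^{|U|}\sup_\phi|\cH_N(U,\phi)+\cH_N(U,-\phi)|&\leq cq^{2N}
\end{split}
\end{equation}

In the situation of section \ref{volume} the numbers $\cE(\chi_j)$ are the same on the torus and on $\bbR^3$. Hence as $M\to\infty$ and then $N\to\infty$, the value of (\ref{ratio}) at $\phi=0$ converges to
\begin{equation} \label{F}
F=\sum_{j=0}^\infty\cE(\chi_j)
\end{equation}
This series converges uniformly, and is analytic and bounded for small $|{\bf h}|$. Each term depends continuously on finitely many states, shifts, and parameters $\si,s,s'$. So $F$ converges whenever these data converge for each $j$.

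For $f\in C_c^\infty$ supported in the unit ball let $|f|$ be its $C^8$ norm. Define
\begin{equation} \label{hstar}
h_0=C_{0,L}f \hs h_j(x)=L^{-\ka j}\int\Ga(x-L^{-j}y)f(y)\,dy \quad (j\geq1)
\end{equation}
These have the required support, and $|{\bf h}|\leq c|f|$. With the canonical scaling $\sum_{j<N}S^jh_j=C_{0,L^N}f$. For $|f|$ small let $F_*(f)$ be the sum (\ref{F}) for these shifts, the map $R_{s_*}$, and the constant orbit $\om_*$.

\begin{lem} \label{classical}
As $\ep\to0$ we have $s_*^4/\ep\to\pi^2/18$. Also $F_*(f)+\int(Cf)^4\to0$, together with its derivatives at $f=0$ in fixed directions.
\end{lem}

\pr At $\ep=0$ the function $D_j$ in the proof of lemma \ref{beta} is $C_{1,L^j}$. Its Fourier transform is $|p|^{-3/2}(\varphi(p)-\varphi(L^jp))$, where $\varphi$ is Lipschitz, rapidly decreasing, and $\varphi(0)=1$. By Parseval's formula $j^{-1}\int D_j^2\to(2\pi^2)^{-1}\log L$. So $b=18\pi^{-2}\log L$ at $\ep=0$. Since $b$ is continuous in $\ep$, the first claim follows from (\ref{sstar}).

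As $\ep\to0$ we have $s_*\to0$ and $\om_*\to\oo$. So $F_*(f)$ converges to the sum (\ref{F}) for $R_0$, $\oo$, and the shifts (\ref{hstar}) at $\ep=0$. There is then no fluctuation, and the left side of (\ref{ratio}) at $\phi=0$ is $-\int(C_{0,L^N}f)^4$. Let $N\to\infty$, and note that $\int(Cf)^4$ is continuous in $\ep$. The derivatives converge because the functions are analytic and uniformly bounded.
\eop

\section{The lattice model} \label{lattice}

\subsection{the initial density}

On the lattice torus of side $M\ell_N$ consider the probability measure
\begin{equation} \label{nuN}
d\nu_N\ \propto\ \exp\Big(-\sum_x(\la\phi_x^4+\mu\phi_x^2)\Big)\,d\mu_{G_N}(\phi)
\end{equation}
where $\mu_{G_N}$ is Gaussian with covariance $G_N$, and $M=M(N)$ is large. By lemma \ref{decomp} the Gaussian field can be written $\phi^0_x+\sum_{j<N}\ell_j^{-\ka}\zeta_j(x/\ell_j)$. The terms are independent, $\phi^0$ has covariance $G_0$, and $\zeta_j$ has covariance $\Ga_j$. Define
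\begin{equation}
s_0^4=\la\ell^\ep \hs s_{j+1}^4=\frac{L^\ep s_j^4}{1+bs_j^4} \hs m=\mu\,\ell^\al s_0^{-2}
\end{equation}
Then $s_j$ converges monotonically to $s_*$. Let $R_j$ be the map with $\si=\si(s_j)$ and fluctuation field $s_j\zeta_j$. In the notation of (\ref{step}) it has $s=s_j(1-c_1/\ell_j)^{1/2}$ and $s'=s_j\ell_j^{-1/2}$. By theorem \ref{smooth}
\begin{equation} \label{errors}
\|R_j-R_{s_j}\|\leq c\,\ell_j^{-1/2}
\end{equation}
The recursion for $s_j$ is arranged so that $(S^{(j)}\phi)(x)=(s_0/s_j)L^{-\ka j}\phi(x/L^j)$.

Change variables to $\psi(x/\ell)=s_0\ell^\ka\phi_x$. The field $\zeta_j$ then enters as $S^{(j)}s_j\zeta_j$, so it is integrated by $R_j$. The interaction is the product over blocks of
\begin{equation}
I^\ell(B,\psi)=\exp\big(-\langle\psi^4+m\psi^2\rangle_B\big)
\end{equation}
where $\langle\cdot\rangle_B$ is the average over $B\cap\ell^{-1}\bbZ^3$. First we integrate the field $\xi(x/\ell)=\ell^\ka\phi^0_x$, which has range $1/8$. Let $I$ have couplings $(1,m)$, write $I^\ell=I+(I^\ell-I)$, and expand. The result is $Z(\om_0,\psi)$ with $\om_0=(1,m,K_0(m))$ and
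\begin{equation}
K_0(m;X,\psi)=\bbE\prod_{B\subset X}\big(I^\ell(B,\psi+s_0\xi)-I(B,\psi)\big)
\end{equation}
The same formula defines a state on $\bbR^3$.

\begin{lem} \label{initial}
Let $\ell$ be sufficiently large and then $s_0$ sufficiently small. Then $K_0(m)$ is analytic in $|m|<1$ with $\|K_0(m)\|\leq\de_1$, on $\bbR^3$ and on the torus. For real $m$ we have $\om_0\in\cB$.
\end{lem}

\pr The Gagliardo--Nirenberg inequality on a block reads $\|g\|_\infty\leq\cO(1)\|g\|_B^{1/6}\|g\|_6^{5/6}$. Since $\frac13+\frac59<1$, Young's inequality bounds any fixed multiple of $\|g\|_\infty^4$ by $\frac14\|g\|_B^2+\|g\|_6^6+\cO(1)$. We use this for $g=\im\psi$. Also $\langle|\psi|^2\rangle_B\geq\int_B|\psi|^2-\cO(\ell^{-1})\|\psi\|_B^2$. Let $\tau$ be the maximum of $|s_0\xi|$ on $B$. Then (\ref{pointwise}) gives for large $\ell$
\begin{equation}
|I^\ell(B,\psi+s_0\xi)|\leq\cO(1)\,e^{8\tau^2}\,\hat W(B,\psi)
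\end{equation}
and $I(B,\psi)$ has the same bound. Let $Y_B$ be the supremum over $\psi$ of $|I^\ell(B,\psi+s_0\xi)-I(B,\psi)|/W(B,\psi)$. For any $\rho>0$ we use the last bound when $\|\psi\|_B\geq\rho$ or $\tau\geq1$. Otherwise we compare the Riemann sum with the integral. This gives
\begin{equation}
Y_B\leq\big(\cO(1)e^{-\rho^2/2}+c_\rho(\ell^{-1}+\tau)\big)\,e^{8\tau^2}
\end{equation}
Take $\rho$ large, then $\ell$ large, then $s_0$ small. Then $(\bbE Y_B^p)^{1/p}\leq\de_1/A$ for $p=L^3$, and the bound follows from (\ref{holder}). Analyticity and the symmetries are clear from the formula.
\eop

Fix $\ell$ so that the errors (\ref{errors}) also sum to less than $\de_1$. For $\la_0$ and $\ep_0$ small, theorem \ref{stable} now provides an $m$ whose orbit converges to $\om_*$. We define $\mu_c=ms_0^2\ell^{-\al}$ and take $\mu=\mu_c$.

\subsection{the scaling limit}

In this subsection constants may depend on $\la$ and $\ep$. We use the following facts from Gunaratnam, Panagiotis, Panis, and Severo (\cite{GPPS}, theorem 1.2 and section 2). They hold for the $\phi^4$ model on $\bbZ^3$ with any positive translation invariant coupling which decays like $|x-y|^{-3-\theta}$ for some $\theta>0$.
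\begin{itemize}
\item The measures with free boundary conditions converge to a Gibbs measure.
\item There are translation invariant Gibbs measures $\nu^\pm$, exchanged by $\phi\to-\phi$, such that every Gibbs measure lies between $\nu^-$ and $\nu^+$ in the stochastic order.
\item Every translation invariant Gibbs measure is a convex combination of $\nu^+$ and $\nu^-$.
\end{itemize}

\begin{thm} \label{limit}
At $\mu=\mu_c$ there is a unique Gibbs measure $\nu$. There is a random tempered distribution $\Phi$ such that along $a_n=1/\ell_n$ we have $\Phi_{a_n}(f)\to\Phi(f)$, in law and with all moments, for all real $f\in C_c^\infty$. The law of $\Phi$ is invariant under dilation by $L$. For $f$ supported in the unit ball with $|f|$ small
\begin{equation} \label{generating}
\log\bbE\,e^{\Phi(f)/s_*}=\frac{(f,Cf)}{2s_*^2}+F_*(f)
\end{equation}
\end{thm}

\pr Let $f$ be as in (\ref{generating}), $a=a_n$, and $g(x)=s_*^{-1}a^{3-\ka}f(ax)$. Translate the Gaussian field in (\ref{nuN}) by $G_Ng$. This shows that the $\nu_N$ expectation of $e^{\Phi_a(f)/s_*}$ is $\exp(\frac12(g,G_Ng))$ times the ratio of the partition functions with and without this shift. For $N>n$ we split $G_Ng$ by lemma \ref{decomp} and insert the pieces at steps $n+j$, $j\geq0$. The shifts are
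\begin{equation} \label{hlattice}
h_j(x)=\frac{s_{n+j}}{s_*}\Big[L^{-\ka j}a^3\sum_{y\in a\bbZ^3}\Ga_{n+j}(x-L^{-j}y)f(y)+1_{j=0}\ a^\al\sum_{y\in\bbZ^3}G_n(y)f(x-ay)\Big]
\end{equation}
They have the right values at the lattice points, which is all the initial density sees. So the logarithm of the ratio is (\ref{ratio}) at $\phi=0$, for the orbit $\om_{n+j}$ and with $N-n$ steps.

The last term in the bracket has Fourier transform $a^\al\hat G_n(ap)\hat f(p)$, and the first is a Riemann sum. By lemma \ref{decomp} we have $|{\bf h}|\leq c|f|$ uniformly in $n$, and as $n\to\infty$ each $h_j$ converges in $C^4$ to the shift (\ref{hstar}).

In particular the expectations of $e^{\Phi_a(f)/s_*}$ are bounded uniformly in $N>n$ and in $n$. With $n=0$ and $f$ concentrated near the origin, this bounds an exponential moment of $\phi_0$. So a subsequence of $\nu_N$ converges to a translation invariant measure $\nu$, and for $|f|$ small the expectations converge too. Now let $n\to\infty$. We have $\om_{n+j}\to\om_*$ and $s_{n+j}\to s_*$, and $(g,Gg)\to s_*^{-2}(f,Cf)$ by lemma \ref{decomp}. By the continuity of (\ref{F}), the logarithm of the $\nu$ expectation converges to the right side of (\ref{generating}).

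This gives convergence in law and of moments for all $f$ supported in the unit ball. With $f_\theta(x)=\theta^{3-\ka}f(\theta x)$ we have
\begin{equation} \label{dilate}
\Phi_a(f)=\Phi_{a/\theta}(f_\theta)
\end{equation}
Taking for $\theta$ a power of $L$ gives convergence for all $f\in C_c^\infty$, and invariance under dilation by $L$. The exponential bound also gives, for $f$ supported in a unit ball with integer center,
\begin{equation} \label{equi}
\sup_n\ \nu\big(|\Phi_{a_n}(f)|^p\big)^{1/p}\leq c_p\,|f|
\end{equation}
By a partition of unity the limiting characteristic functional is continuous on Schwartz space. Minlos' theorem then provides $\Phi$.

Next we show that $\nu$ is a Gibbs measure. Under $\nu_N$ the conditional law of the spins in a finite set $\La'$ is a continuous function of the numbers $G_N^{-1}(x,y)$, $x,y\in\La'$, and of the fields $\sum_{y\notin\La'}G_N^{-1}(x,y)\phi_y$, $x\in\La'$. For a convolution operator $D$ on the torus, translation invariance gives
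\begin{equation}
\nu_N\big((D\phi)_x^2\big)\leq\|\hat D\|_\infty^2\ \nu_N(\phi_0^2)
\end{equation}
Now $1/\hat G_N\to1/\hat G$ uniformly, and the kernel of $G^{-1}$ is summable. So in these fields we may replace $G_N^{-1}$ by a truncation of $G^{-1}$ to a large fixed range, with a mean square error which is uniformly small for large $N$. The same truncation is possible under $\nu$. Hence the DLR equations pass to the limit. The measure $\nu$ is tempered by the ergodic theorem, since $\nu(\phi_0^2)<\infty$.

Thus $\nu$ is a convex combination of $\nu^\pm$, and
\begin{equation}
\nu\big(\Phi_a(f)^2\big)=\nu^+\big(\Phi_a(f)^2\big)\geq\nu^+(\phi_0)^2\,a^{-2\ka}\Big(a^3\sum_xf(ax)\Big)^2
\end{equation}
By (\ref{equi}) this forces $\nu^\pm(\phi_0)=0$. Stochastically ordered measures with the same means coincide, so the Gibbs measure is unique.
\eop

\section{Conformal invariance} \label{conformal}

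\subsection{the Ward identity}

The function $F_*$ depends only on the fixed point, so we may study it with any orbit which converges to $\om_*$. From now on $s=s_*$, $R$ has the parameters $(\si(s_*),s_*,0)$, and $S$ is the canonical scaling. Theorem \ref{stable} with $K_0=0$ gives an $m$ such that the orbit $\om_j$ of $(1,m,0)$ converges to $\om_*$. Put $P(z)=z^4+mz^2$. This is a continuum model of the kind studied in \cite{BMS03}.

We measure lengths and fields in the units reached after $n$ steps, and perform $N$ further steps. Let $a=L^{-n}$ and $\rho=L^N$. On the torus of side $M\rho$ the initial density and its convolution are
\begin{equation}
Z_a(\psi)=\exp\Big(-a^{-3}\int P(a^\ka\psi)\Big) \hs \cZ(h)=\bbE\,Z_a(s\xi+h)
\end{equation}
where $\xi$ has covariance $C_{a,\rho}$. Fix a real $f$ supported in the unit ball with $|f|$ small, and put
\begin{equation}
h=C_{a,\rho}f \hs F_{n,N}(f)=\log\cZ(h)-\log\cZ(0)
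\end{equation}
This is (\ref{ratio}) at $\phi=0$ for the orbit $\om_{n+j}$ and the shifts (\ref{hstar}), except that $h_0=C_{a,L}f$. As $M$, $N$, $n$ tend to infinity in this order, $F_{n,N}\to F_*$. By analyticity the derivatives in $f$ converge too. In particular the continuum model has the same scaling limit as the lattice model.

Let $v$ be a generator of the M\"obius group. It is a linear combination of constant fields, rotations, the field $x$, and the fields $2(e\cdot x)x-|x|^2e$. In each case $w=\frac13\nabla\cdot v$ is affine and
\begin{equation} \label{killing}
(v(x)-v(y))\cdot(x-y)=\tfrac12(w(x)+w(y))\,|x-y|^2
\end{equation}
It acts on fields and on test functions by
\begin{equation}
\cD\psi=v\cdot\nabla\psi+\ka w\psi \hs \dot f=-\cD^Tf=v\cdot\nabla f+(3-\ka)wf
\end{equation}
Constants may now depend on $f$ and $v$. From (\ref{killing}) and the identity $(x\cdot\nabla+2\ka)\ga_l=-l\,\pa_l\ga_l$ we get on $\bbR^3$
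\begin{equation} \label{kernel}
\cD C_{a,\rho}+C_{a,\rho}\cD^T=Q_a-Q_\rho \hs Q_l(x,y)=\tfrac12(w(x)+w(y))\,\ga_l(x-y)
\end{equation}

Let $\vartheta$ be a smooth radial function which is 1 near the origin and supported in $|x|<1/8$. On the torus we replace $v$ by $\vartheta(x/M\rho)v(x)$, and define $w,\cD,Q_l$ from this field. Then (\ref{kernel}) acquires an extra term $Q'$. This kernel has range $\rho/8$, is bounded by $c_{n,N}M$, and vanishes within a distance of order $M$ from the origin.

For a kernel $Q$ let $\De_Q=\int\!\!\int Q(x,y)\,\de^2/\de\psi(x)\de\psi(y)$. Define
\begin{equation} \label{dotZ}
\dot Z_a(\psi)=dZ_a(\psi)[\cD\psi]-\frac{s^2}2\De_{Q_a+Q'}Z_a(\psi) \hs \dot\cZ(h)=\bbE\,\dot Z_a(s\xi+h)
\end{equation}
Gaussian integration by parts and (\ref{kernel}) give the Ward identity
\begin{equation} \label{ward}
\dot\cZ(h)=d\cZ(h)[\cD h]-\frac{s^2}2\De_{Q_\rho}\cZ(h)
\end{equation}
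It also holds with $0$ in place of $h$. Put $Y_{n,N}=\dot\cZ(h)/\cZ(h)-\dot\cZ(0)/\cZ(0)$.

\begin{lem} \label{infrared}
For $M$ sufficiently large $\ |dF_{n,N}(f)[\dot f]-Y_{n,N}|\leq c\,a^\al+c\,(Lq^2)^N$.
\end{lem}

\pr By (\ref{kernel}) we have $\cD h=C_{a,\rho}\dot f+Q_af-Q_\rho f$. We insert this in $d\log\cZ(h)$. The first term gives $dF_{n,N}(f)[\dot f]$. The second is a variation of $h_0$ of norm at most $ca^\al$, and so contributes at most $ca^\al$.

The other terms belong to the last scale. By (\ref{ratio})
\begin{equation}
\log\cZ(h+S^N\phi)=\log\cZ(S^N\phi)+\cH_N(\phi)+\textrm{const}
\end{equation}
and the first term on the right is even in $\phi$. So $Q_\rho f$ contributes $d\cH_N(0)[S^{-N}Q_\rho f]$. We have $\|S^{-N}Q_\rho f\|\leq c\rho^{1-\ka}\leq c(Lq)^N$. By (\ref{last}) the contribution is at most $c(Lq^2)^N$.

Finally let $\zeta$ be Gaussian with covariance $\ga$, and $\tilde\zeta(x)=w(\rho x)\zeta(x)$. In the units of the last scale $Q_\rho$ is the symmetric part of $\bbE\,\tilde\zeta(x)\zeta(y)$. Therefore
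\begin{equation}
\frac{\De_{Q_\rho}\cZ(h)}{\cZ(h)}-\frac{\De_{Q_\rho}\cZ(0)}{\cZ(0)}=\bbE\Big(d^2\cH_N(0)[\tilde\zeta,\zeta]+d\cH_N(0)[\tilde\zeta]\ d\cH_N(0)[\zeta]\Big)
\end{equation}
For connected $U\supset B_0$ we have $\|\tilde\zeta\|_U\leq c\rho|U|\,\|\zeta\|_U$ and $\bbE\|\zeta\|_U^2\leq c|U|$. The second derivative sees only the even part of $\cH_N$. So by (\ref{last}) and Cauchy's bound both terms are at most $c\rho q^{2N}$.
\eop

\subsection{the flow of the insertion}

We estimate $Y_{n,N}$ by treating $\dot Z_a$ as a tangent vector. Return to the original units, in which $a=1$ and $w(x)$ becomes $\tilde w(x)=w(ax)$. After an integration by parts in the first term of (\ref{dotZ}), and apart from $Q'$, the ratio $\dot Z_a/Z_a$ is
\begin{equation} \label{insertion}
\begin{split}
&\int\tilde w\,\Big(3P(\psi)-\ka\psi P'(\psi)+\frac{s^2}2\ga(0)P''(\psi)\Big) \\
&\quad-\frac{s^2}4\int\!\!\int(\tilde w(x)+\tilde w(y))\,\ga(x-y)\,P'(\psi(x))P'(\psi(y))
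\end{split}
\end{equation}
Split the integrals into blocks, and let $O(X,\psi)$ collect the terms whose blocks have union $X$. This $X$ is connected with $|X|\leq2$. Define
\begin{equation}
\dot\om_0[\tilde w]=(0,0,\dot K) \hs \dot K(X)=I(X)O(X) \hs \dot\om_{j+1}[\tilde w]=dR(\om_j,0)\,\dot\om_j[\tilde w]
\end{equation}
By (\ref{w1}) we have $|\dot K(X)|\leq c\sup_X|\tilde w|\,W(X)$. The derivative of $Z(\om_0,\psi)$ in the direction $\dot\om_0$ is $Z(\om_0,\psi)$ times (\ref{insertion}). On $\bbR^3$ the recursion makes sense for unbounded $\tilde w$ by locality, and it is linear in $\tilde w$. All the $\dot\om_j[\tilde w]$ are even, and $\dot\om_j[1]\in\cB$.

Let $z_i$ be the operator which multiplies the component of a state at a block or polymer $X$ by the $i$th coordinate $z_i(X)$ of its barycenter.

\begin{lem} \label{affine}
On $\bbR^3$ we have $\dot\om_j[x_i]=L^j\big(z_i\,\dot\om_j[1]+\varrho_{j,i}\big)$, where $\varrho_{j,i}$ is an invariant state of finite norm and
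\begin{equation}
\|\varrho_{j+1,i}\|\leq\tfrac12\|\varrho_{j,i}\|+c\,\|\dot\om_j[1]\|
\end{equation}
\end{lem}

\pr Define $\varrho_j=\varrho_{j,i}$ by the first formula. A translation by $k\in\bbZ^3$ at step $j$ is a translation by $L^jk$ in the original units. It adds $L^jk_i\dot\om_j[1]$ both to $\dot\om_j[x_i]$ and to $L^jz_i\dot\om_j[1]$. So $\varrho_j$ is invariant. It is even, and it changes sign under reflection. Hence its $u$ and $m$ components vanish, and the same holds for $dR\,\varrho_j$. By lemma \ref{contract} and (\ref{close}) we have $\|dR\,\varrho_j\|\leq\cO(L^{1/2})\|\varrho_j\|$.

The recursion reads
\begin{equation}
\varrho_{j+1}(U)=L^{-1}(dR\,\varrho_j)(U)+L^{-1}\Big(dR\,\big((z_i-Lz_i(U))\,\dot\om_j[1]\big)\Big)(U)
\end{equation}
The first term has norm at most $\frac12\|\varrho_j\|$ for large $L$. By locality the second involves only polymers with $|z_i(X)-Lz_i(U)|\leq c|U|$. The factor $|U|$ is absorbed because $dR$ is bounded into the norm $\|\cdot\|_+$. So this term has norm at most $c\|\dot\om_j[1]\|$.
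\eop

For $\tilde w(x)=w(ax)$ with $w$ affine we abbreviate $\dot\om_j[\tilde w]$ to $\dot\om_j$. Since $aL^{n+j}=L^j$, the lemma shows that the restriction of $\dot\om_{n+j}$ to polymers within distance $d$ of the origin has norm at most
\begin{equation} \label{growth}
c\,\theta_{n+j}\,L^j(1+d) \hs \theta_j=\|\dot\om_j[1]\|+\sum_i\|\varrho_{j,i}\|
\end{equation}

Differentiating (\ref{chi}) and $\cH_N(0)$ along this tangent orbit leads us to define $\dot\chi_0=0$ and
\begin{equation} \label{dotchi}
\begin{split}
\dot\chi_{j+1}={}&dR(\om_{n+j}+\chi_j,h_j)\,\dot\chi_j+\big(dR(\om_{n+j}+\chi_j,h_j)-dR(\om_{n+j},0)\big)\,\dot\om_{n+j} \\
\dot\cH_N={}&\sum_{U\supset B_0}\Big[dH(U,\om_{n+N}+\chi_N,0)\,\dot\chi_N \\
&\qquad+\big(dH(U,\om_{n+N}+\chi_N,0)-dH(U,\om_{n+N},0)\big)\,\dot\om_{n+N}\Big]
\end{split}
\end{equation}
The $\dot\chi_j$ are localized. At a polymer $U\supset B_0$ these formulas involve $\dot\om$ only within distance $c|U|$ of the origin. The resulting factor $|U|$ from (\ref{growth}) is absorbed by the norm $\|\cdot\|_+$ or by (\ref{Hbound}). We claim that
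\begin{equation} \label{Y}
\lim_{M\to\infty}Y_{n,N}=\sum_{j<N}\cE(\dot\chi_j)+\dot\cH_N
\end{equation}

To see this, include the $Q'$ term in the tangent vector $\dot\om_0$ on the torus. For this we assign each pair of blocks which it couples to a connected polymer containing both, with at most $c_{n,N}$ blocks. The identity (\ref{ratio}) holds for the orbit starting from $\om_0+\tau\dot\om_0$ when $\tau$ is small. Its derivative at $\tau=0$ expresses $Y_{n,N}$ as the torus version of the right side of (\ref{Y}). All the tangent vectors on the torus have norm at most $c_{n,N}M$. By locality they agree with those on $\bbR^3$ for connected $U\supset B_0$ with $|U|\leq M/c_{n,N}$. By (\ref{Hbound}) the larger polymers contribute at most $c_{n,N}M\exp(-M/c_{n,N})$. This proves (\ref{Y}).

The next lemma says that a dilation of the critical model is still critical, to first order.

\begin{lem} \label{decay}
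If $\ep$ is sufficiently small then $\theta_j\to0$.
\end{lem}

\pr By lemma \ref{affine} it is enough to show that $\dot\om_j[1]\to0$. Take $v=x$, so that $w=1$. Take $N=1$ and a small nonzero $f\geq0$ independent of $\ep$. By lemma \ref{infrared} the limit (\ref{Y}) is bounded in $n$. This limit is the derivative at $\om_n$, in the direction $\dot\om_n[1]$, of the function
\begin{equation}
\Psi(\om)=\sum_{U\supset B_0}\big[H(U,R(\om,h_0),0)-H(U,R(\om,0),0)\big]
\end{equation}
As $n\to\infty$ the differential $d\Psi(\om_n)$ converges in norm to $d\Psi(\om_*)$, with $h_0=C_{0,L}f$.

If $s_*$ is replaced by $0$, then (\ref{ratio}) gives $\Psi(1,m,0)=-\int(h_0^4+mh_0^2)$. By theorem \ref{smooth} it follows that $d\Psi(\om_*)e_*$ is within $cs_*^2$ of $-\int h_0^2$, and so is not zero for small $\ep$. The second alternative in lemma \ref{dichotomy} would thus make (\ref{Y}) unbounded. Hence the first alternative holds.
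\eop

\begin{thm} \label{wardthm}
For every M\"obius generator $v$, and every real $f$ supported in the unit ball with $|f|$ sufficiently small, $dF_*(f)[\dot f]=0$.
\end{thm}

\pr Put $\bar\theta_n=\sup_{j\geq n}\theta_j$. Consider the last term in the equation for $\dot\chi_{j+1}$. It vanishes when $\chi_j$ and $h_j$ do. Since $\dot\om_{n+j}$ is even, its odd part is an odd function of $(\chi_j^o,h_j)$ and its even part is an even function. By theorem \ref{smooth}, lemma \ref{defect}, and (\ref{growth}), these parts are bounded by $c\bar\theta_nL^jq^j$ and $c\bar\theta_nL^jq^{2j}$.

In the first term, the blocks of $dR$ which preserve parity satisfy (\ref{diagonal}). The blocks which change parity vanish when $\chi_j^o=h_j=0$, and so have norm at most $q^{j+2}/4$ for $|f|$ small. Hence
\begin{equation}
t_j=\max\big\{q^{-j}\|\dot\chi_j^o\|,\ q^{-2j}\|\dot\chi_j^e\|\big\} \quad\textrm{satisfies}\quad t_{j+1}\leq\tfrac12t_j+c\,\bar\theta_nL^j
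\end{equation}
So $t_j\leq c\bar\theta_nL^j$, and $|\cE(\dot\chi_j)|\leq c\bar\theta_n(Lq^2)^j$.

The function $H(U,\om,0)$ is even in $\om^o$. Therefore
\begin{equation}
|\dot\cH_N|\leq c\big(\|\dot\chi_N^e\|+\|\chi_N^o\|\,\|\dot\chi_N^o\|\big)+c\,\bar\theta_nL^N\big(\|\chi_N^e\|+\|\chi_N^o\|^2\big)\leq c\,\bar\theta_n(Lq^2)^N
\end{equation}
Since $Lq^2<1$, the right side of (\ref{Y}) is bounded by $c\bar\theta_n$ uniformly in $N$. In lemma \ref{infrared} let $M\to\infty$, then $N\to\infty$, and then $n\to\infty$. The result follows from lemma \ref{decay}.
\eop

\subsection{proof of the main result}

We begin with part 2 of theorem \ref{main}. By (\ref{kernel}) we have $2(f,C_{a,\rho}\dot f)=(f,(Q_\rho-Q_a)f)$. This tends to zero as $a\to0$ and $\rho\to\infty$, so $(f,C\dot f)=0$. By theorem \ref{wardthm} the derivative of (\ref{generating}) in the direction $\dot f$ vanishes. Expanding in $f$ and polarizing, we get
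\begin{equation} \label{moments}
\sum_{i=1}^k\bbE\,\big[\Phi(f_1)\cdots\Phi(\dot f_i)\cdots\Phi(f_k)\big]=0
\end{equation}
for test functions supported in the unit ball. Dilation by $L$ preserves the law of $\Phi$ and the space of generators, so (\ref{moments}) holds for all $f_i\in C_c^\infty$.

Let $g_t$ be a piecewise smooth path of M\"obius transformations such that $g_t(\infty)$ avoids the supports of the $f_i$. The $t$ derivative of $(f_i)_{g_t}$ is obtained by applying a generator to it, the same one for each $i$. By (\ref{moments}) the moment $\bbE\prod_i\Phi((f_i)_{g_t})$ is constant along the path.

Now let $g$ preserve orientation, with $g(\infty)$ outside the supports. If $g(\infty)=\infty$ we join $g$ to the identity through similarities. Otherwise we use a partition of unity to make the $k$ supports so small that some ray from $g(\infty)$ misses them all. Special conformal maps centered at a point on the backward extension of this ray give a path from the identity to a map $g_1$, along which the image of $\infty$ runs down the ray to $g(\infty)$. Then $g_1^{-1}g$ is a similarity which preserves orientation, so the path can be continued to $g$ with the image of $\infty$ fixed. Thus all moments are invariant under $g$. They determine the law, since each $\Phi(f)$ has an exponential moment. Finally the map $x\to-x$ reverses orientation, and it preserves the law of $\Phi$ because it preserves the unique Gibbs measure $\nu$. This proves part 2.

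For part 4, the covariance of $\Phi$ is a translation and rotation invariant distribution, homogeneous of degree $-2\ka>-3$. So it is a multiple of $C$. By (\ref{generating})
\begin{equation}
\log\bbE\,e^{\Phi(f)}=\tfrac12(f,Cf)+F_*(s_*f)
\end{equation}
and $F_*$ is analytic and bounded uniformly in $\ep$. So the multiple is within $cs_*^2\leq c\sqrt\ep$ of 1. By lemma \ref{classical} the fourth cumulant is $-24s_*^4(\int\prod_iCf_i+o(1))$, which is (\ref{cumulant}). The restriction to the unit ball is removed by a dilation, which changes the integral by a factor tending to 1 as $\ep\to0$. For $\ep_0$ small the cumulant is not identically zero, so $\Phi$ is not Gaussian.

For part 1, let $a\to0$ along any sequence and write $a=\theta a_n$ with $1\leq\theta\leq L$. Passing to a subsequence we may assume that $\theta\to\theta_0$. By (\ref{dilate}), (\ref{equi}), and theorem \ref{limit}, $\Phi_a(f)$ converges in law and with all moments to $\Phi(f_{\theta_0})$. By part 2 this has the law of $\Phi(f)$. The limit does not depend on $\la$ because (\ref{generating}) does not. If the susceptibility $\sum_x\nu(\phi_0\phi_x)$ were finite, the variance of $\Phi_a(f)$ would be at most a constant times $a^{3-2\ka}$. This contradicts part 4.

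For part 3, recall that $\nu$ is the limit of the measures with free boundary conditions. By a Fourier transform in $x'=(x_2,x_3)$, the kernel $(t-\De)^{-1}(x,y)$ is a positive mixture of the kernels $\tau^{|x_1-y_1|}e^{ip\cdot(x'-y')}$ with $0<\tau<1$. Let $\tilde y$ be the image of $y$ in the plane $x_1=-1/2$. Then (\ref{coupling}) shows that $\cJ(x-\tilde y)$ is a positive semi-definite kernel on the half space $x_1\geq0$. By the criterion of \cite{FILS78} the free measures on boxes symmetric about this plane are reflection positive. The property passes to $\nu$, and then by (\ref{equi}) to $\Phi$ with the plane $x_1=0$. Euclidean invariance gives it for all planes.

The measure $\nu$ also satisfies the FKG inequality. Choose test functions $f_i^+\geq|f_i|$ pointwise. Then $\Phi_a(f_i^+)\pm\cos\Phi_a(f_i)$ and $\Phi_a(f_i^+)\pm\sin\Phi_a(f_i)$ are increasing functions of the spins. As in \cite{New80} it follows in the limit that
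\begin{equation}
\big|\mathrm{Cov}\big(e^{i\Phi(f_1)},e^{i\Phi(f_2)}\big)\big|\leq4\,\mathrm{Cov}\big(\Phi(f_1^+),\Phi(f_2^+)\big)
\end{equation}
By part 4 the right side tends to zero when $f_2$ and $f_2^+$ are translated to infinity. So $\Phi$ is mixing, and theorem \ref{main} is proved.
\eop

\appendix

\section{Decomposition of the lattice covariance} \label{app}

Here we prove lemma \ref{decomp}. On $[-\pi,\pi]^3$ we have $\hat G(p)=(2\sum_i(1-\cos p_i))^{-\al/2}$, so $\hat G(p)-|p|^{-\al}$ is bounded and nonnegative. Let $\vartheta$ be the cutoff function of section \ref{conformal}.

First we claim that $G=C+g$ on $\bbZ^3\setminus\{0\}$, where $g$ is smooth and even on $\bbR^3\setminus\{0\}$ and
\begin{equation} \label{gdecay}
|\pa^\beta g(x)|\leq c_\beta\,|x|^{-2\ka-2-|\beta|} \hs |x|\geq1
\end{equation}
The difference $G-C$ has three parts. The first has Fourier transform $\vartheta(p)(\hat G(p)-|p|^{-\al})$, whose derivatives of order $k$ are bounded by $c_k|p|^{2-\al-k}$. A dyadic decomposition in $p$ gives (\ref{gdecay}) for this part. The second has Fourier transform $-(1-\vartheta(p))|p|^{-\al}$, and decays rapidly at infinity with all derivatives. The third consists of the Fourier coefficients of the smooth periodic function $(1-\vartheta)\hat G$. These decay rapidly, and we extend them to $\bbR^3$ with a translate of $\vartheta$ at each site. This proves the claim, and also that $G/C\to1$.

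The corrections coming from $g$ are not positive definite, so we add a telescoping term which dominates them at high frequency. Let $\Theta$ be the product of $\ga$ and the function with Fourier transform $(1+|p|^2)^{-10}$. It is supported in $|x|<1/8$. Its Fourier transform is a convolution of nonnegative functions, and is comparable to $(1+|p|)^{-20}$. Define
\begin{equation}
\begin{split}
g_j(x)&=g(x)\big(1-\vartheta(x/\ell_j)\big) \\
D_j(x)&=C_{\ell_j,\infty}(x)+g_j(x)+\ell_j^{-2\ka-1}\Theta(x/\ell_j) \\
G_j&=G-D_j \ \textrm{ on }\bbZ^3 \hs \Ga_j(x)=\ell_j^{2\ka}(D_j-D_{j+1})(\ell_jx)
\end{split}
\end{equation}
The support properties and the recursion for $G_j$ follow from these definitions, and $D_j\to0$ pointwise. Since $2\ka+2>3$, (\ref{gdecay}) shows that all derivatives of $\ell_j^{2\ka+2}g_j(\ell_jx)$ are integrable, uniformly in $\ell$ and $j$. Hence
\begin{equation} \label{ghat}
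|\hat g_j(p)|\leq\cO(1)\,\ell_j^{\al-2}(1+\ell_j|p|)^{-20}
\end{equation}

It follows that $\Ga_j=\Ga+\ell_j^{-1}N_j$, where
\begin{equation}
\big|\hat N_j(p)-\hat\Theta(p)+L^{2-2\ka}\hat\Theta(Lp)\big|\leq\cO(1)\,\ell_j^{-1}(1+|p|)^{-20}
\end{equation}
For $|p|\geq1$ and $L$ large we have $L^{2-2\ka}\hat\Theta(Lp)\leq\frac12\hat\Theta(p)$. So $\hat N_j\geq0$ there when $\ell$ is large. For $|p|\leq1$ the function $\hat\Ga$ is bounded below. Thus $\Ga_j'=N_j+c_1\Ga$ is admissible, for a constant $c_1$ depending only on $L$. This proves the first part of the lemma.

For the second part, Poisson summation gives $\hat G_j(p)=\hat G(p)-\sum_{k\in\bbZ^3}\hat D_j(p+2\pi k)$. We have $\hat C_{\ell_j,\infty}(p)=|p|^{-\al}-\hat C_{0,\ell_j}(p)$, and this decays rapidly in $\ell_j|p|$. With (\ref{ghat}) we get on $[-\pi,\pi]^3$
\begin{equation}
\Big|\hat G_j(p)-\hat C_{0,\ell_j}(p)-\big(\hat G(p)-|p|^{-\al}\big)\Big|\leq\cO(1)\,\ell_j^{\al-1}(1+\ell_j|p|)^{-20}
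\end{equation}
The function $\hat C_{0,\ell_j}(p)=\ell_j^\al\hat C_{0,1}(\ell_jp)$ is comparable to $(\ell_j^{-1}+|p|)^{-\al}$. For large $\ell$ the same is therefore true of $\hat G_j$. This gives the stated bounds, and the limit of $\ell_j^{-\al}\hat G_j(p/\ell_j)$ can be read off. It also shows that $1/\hat G_j$ is uniformly small near $p=0$ for large $j$. Away from $p=0$ we have $\hat G_j\to\hat G$ uniformly. So $1/\hat G_j\to1/\hat G$ uniformly.
\eop

\end{document}
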